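\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\df}{\operatorname{df}}
\newcommand{\pr}{\operatorname{pr}}

\title{Graph Estimation for Non-Gaussian Pairwise Models\\ with Arbitrarily Strong Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guarantees for efficient estimators of non-Gaussian conditional independence graphs rest on irrepresentability, restricted eigenvalues or bounded interactions. We show that none of these is needed. Consider a continuous pairwise model on $d$ variables with maximum degree $s$, whose potentials are approximated by $r$ basis functions. Our assumptions concern only the score of each variable on its own scale. We give an estimator whose running time is polynomial with an exponent free of $s$, and which recovers the graph from $(2r)^{C_s(\log\log d)^s}$ observations, up to factors for edge strength, regularity and confidence. The magnitude of the potentials enters this bound only through an iterated logarithm. The result covers log-concave models with polynomial potentials, additive regression models with Gaussian errors and arbitrarily dependent features, and nonparametric models with analytic potentials.

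\medskip\noindent\emph{Keywords:} additive models; concurvity; conditional independence; graphical models; non-Gaussianity; score matching.
\end{abstract}

\section{Introduction}

Suppose that we observe $n$ independent copies of $x=(x_1,\dots,x_d)$, and that the conditional distribution of each $x_j$ given the rest depends on a set $S_j$ of at most $s$ variables. The sets $S_j$ form the conditional independence graph. We wish to recover it when $n\ll d$ and the dependence is non-linear.

Voorman, Shojaie \& Witten (2014) approach this problem by expanding each pairwise effect in $r$ basis functions and applying a group lasso penalty. Their consistency theorem assumes an irrepresentability condition and a lower bound on eigenvalues. Such conditions fail when a sum of functions of a few variables is nearly constant, which is common when interactions are strong. The relevant signal may then be the small remainder left when several large terms cancel, and it can be nearly uncorrelated with every one of them. Examining all subsets of size $s$ avoids the difficulty, but takes time of order $d^s$.

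We show that neither the conditions nor the exhaustive search is necessary. As an illustration, consider a density proportional to
\[
\exp\Big\{-\tfrac12x^T\Theta x-\sum_{(j,k)\in E}(a_{jk}x_j-b_{jk}x_k)^4\Big\},
\]
where the graph $E$ has degree at most $s$, $\Theta$ is positive definite with off-diagonal support in $E$, and the coefficients are otherwise arbitrary. Suppose that a non-Gaussian analogue of the partial correlation is bounded below on the edges. Then we recover $E$ in polynomial time from $\exp\{C_s(\log\log d)^s\}$ observations, even if the coefficients and the condition number grow polynomially in $d$. This sample size is smaller than every power of $d$. The degree of the polynomial running time does not depend on $s$.

Section~\ref{sec:model} sets out the model and Section~\ref{sec:previous} reviews earlier work. The estimator is defined in Section~\ref{sec:method} and analysed in Section~\ref{sec:theory}. Section~\ref{sec:ext} treats directed graphs and higher-order interactions, and Section~\ref{sec:disc} discusses limitations. Proofs are in the Appendix.

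\section{Modeling conditional dependence}\label{sec:model}

Let $p_j(y\mid x_{-j})$ be the conditional density of $x_j$. We assume that it is positive and differentiable in $y\in\R$, and that it depends on $x_{-j}$ only through $\{x_k:k\in S_j\}$, where $|S_j|\le s$. Write $\|Z\|_{L_2}=(\E Z^2)^{1/2}$; an unmarked norm is the Euclidean or operator norm. The score of $x_j$ and its natural scale are
\[
g_j(x)=\frac{\partial}{\partial x_j}\log p_j(x_j\mid x_{-j}),\qquad \sigma_j=1/\|g_j\|_{L_2}.
\]
The scale $\sigma_j$ is unknown, and may be far smaller than the standard deviation of $x_j$. In the following conditions $B,L\ge1$ and $0<\kappa\le1$.

\begin{condition}[Pairwise potentials]\label{c1}
For known functions $\psi_{jk}$ with values in $\R^r$,
\[
\log p_j(y\mid x_{-j})=\beta_{jj}^T\psi_{jj}(y)+\sum_{k\in S_j}\beta_{jk}^T\psi_{jk}(y,x_k)+e_j(y,x_{-j}),
\]
where $\sum_k\|\beta_{jk}\|^2\le B^2$ and $\|e_j(x_j+h,x_{-j})-e_j(x_j,x_{-j})\|_{L_2}\le\eta$ for $|h|\le\sigma_j$. Moreover, $1/B\le\sigma_j\le B$.
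\end{condition}

The term $e_j$ absorbs the normalizing constant, so $\eta=0$ when the potentials lie in the span of the bases. The bases need not be bounded, orthogonal or linearly independent. One should think of $B$ as a very crude bound.

\begin{condition}[Regular score]\label{c2}
We have $\|g_j^2\|_{L_2}\le L/\sigma_j^2$ and, for $|h|\le\sigma_j$,
\[
\big\|\log p_j(x_j+h\mid x_{-j})-\log p_j(x_j\mid x_{-j})-hg_j(x)\big\|_{L_2}\le Lh^2/\sigma_j^2 .
\]
\end{condition}

This bounds the kurtosis and the curvature of the total score in its own units. It places no bound on the individual potentials. Every Gaussian distribution satisfies it with $L=2$.

\begin{condition}[Edge strength]\label{c3}
For each $k\in S_j$, \ $\kappa_{jk}^2:=\sigma_j^2\,\E\{\operatorname{var}(g_j\mid x_{-k})\}\ge\kappa^2$.
\end{condition}

Thus $\kappa_{jk}^2$ is the fraction of the variance of the score that is lost when $x_k$ is hidden. For a Gaussian distribution with precision matrix $\Theta$, it is the squared partial correlation $\Theta_{jk}^2/(\Theta_{jj}\Theta_{kk})$.

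\section{Previous work}\label{sec:previous}

\subsection{Gaussian data and linear regression}

Neighborhood selection (Meinshausen \& B\"uhlmann, 2006) requires an irrepresentability condition. Misra, Vuffray \& Lokhov (2020) showed that $O(s\kappa^{-2}\log d)$ observations suffice for any Gaussian model with partial correlations of at least $\kappa$, using time $d^{O(s)}$. Kelner et al.\ (2020) removed the exhaustive search for attractive and walk-summable models.

For sparse linear regression, Kelner et al.\ (2023) asked whether every design admits a small dictionary that correlates with all sparse signals. Chandrasekaran, Meka \& Stavropoulos (2025) treated arbitrary designs when the support is drawn at random. Our Theorem~\ref{thm:list} follows the dictionary viewpoint of these papers, but applies to groups of basis functions and to every support.

\subsection{Non-Gaussian data}

Penalized estimators for exponential family and nonparametric pairwise models have been analysed under incoherence or sparse eigenvalue conditions (Yang et al., 2015; Sun, Kolar \& Xu, 2015; Yang, Ning \& Liu, 2018). Shah, Shah \& Wornell (2021) replaced these by bounded variables, bounded parameters and a condition on each edge. Their sample size is logarithmic in $d$, but exponential in the total strength of the interactions at a node. Smedira et al.\ (2026) analysed score matching for polynomial potentials on unbounded domains, with a sample size polynomial in $d$.

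Our method uses three known ideas. The first is that discriminating data from a slightly perturbed copy is closely related to score matching (Hyv\"arinen, 2005; Gutmann \& Hirayama, 2011; Ceylan \& Gutmann, 2018). The second is that a log-determinant criterion can put a family of vectors in a well-spread position (Forster, 2002; Cohen \& Peng, 2015); Lemma~\ref{lem:fit} is a hierarchical version of this. The third is that a graph with many large eigenvalues has a small set that retains a random walk (Arora, Barak \& Steurer, 2015). Lemma~\ref{lem:cover} adapts that argument to the doubly logarithmic walk lengths familiar from log-Sobolev inequalities (Diaconis \& Saloff-Coste, 1996).

\section{Method}\label{sec:method}

\subsection{An additive regression for the score}

Fix a node $j$ and a step $h>0$. Draw a uniform sign $\zeta\in\{-1,1\}$ independently of $x$, and put $w=x_j-\zeta h/2$. By Bayes' rule,
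\begin{equation}\label{eq:bayes}
\E(\zeta\mid w,x_{-j})=\tanh(v/2),\qquad v=\log\frac{p_j(w+h/2\mid x_{-j})}{p_j(w-h/2\mid x_{-j})}.
\end{equation}
In a pairwise model, $v$ is a sum of functions of the pairs $(w,x_k)$, whether or not the conditional mean of $x_j$ is additive. When $h/\sigma_j$ is small, $\tanh(v/2)$ is close both to $v/2$ and to $hg_j/2$. We can therefore test an edge by asking how much less of $\zeta$ is explained when $x_k$ is withheld.

Given a batch of $m$ observations, each with its own sign, let $\Psi_k$ be the $m\times r$ matrix whose rows are the values of
\begin{equation}\label{eq:design}
\frac B2\{\psi_{jk}(w+h/2,x_k)-\psi_{jk}(w-h/2,x_k)\}^T ,
\end{equation}
the second argument being omitted for $k=j$. The regression function is close to a combination of $K=s+1$ of these matrices.

\subsection{A convex substitute for exhaustive search}

From any matrices $\Psi_1,\dots,\Psi_d$, Algorithm~\ref{alg:list} in the Appendix constructs a list $\mathcal L$ of positive semidefinite $m\times m$ matrices of small trace. Define
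\begin{equation}\label{eq:N}
\|\xi\|_*=2^{K/2+1}\max_{\Delta\in\mathcal L}(\xi^T\Delta\xi)^{1/2},\qquad
N(y)=\min_{\xi\in\R^m}\big(\|y-\xi\|+\|\xi\|_*\big).
\end{equation}
Then $N$ is a seminorm, and $N(y)\le\min(\|y\|,\|y\|_*)$. We will see that $N$ nearly equals the Euclidean norm on combinations of any $K$ of the matrices, and that it is small on noise. Applied to the vector of signs, it therefore estimates the norm of the regression function.

When $\|y\|=m^{1/2}$, the minimum in \eqref{eq:N} is attained within distance $m^{1/2}$ of $y$. The projected subgradient method finds its value to within $1$ in $O(2^Km)$ steps.

\subsection{Estimating the graph}

\begin{algo}[Neighborhood estimation]\label{alg:main}
Set $\alpha=\kappa^2/(10^5L)$ and $\mathcal H=\{2^i\alpha/B:0\le i\le\lceil\log_2(4B^2)\rceil\}$. Let $b$ be the least odd integer exceeding $8\log(d^2|\mathcal H|/\delta)$, and split the data into $b$ batches of size $m=\lfloor n/b\rfloor$. For each node $j$:
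\begin{enumerate}
\item For each $h\in\mathcal H$, each $k\in\{0,1,\dots,d\}\setminus\{j\}$ and each batch, form the matrices \eqref{eq:design}. If $k\ne0$, replace $\Psi_k$ by zero. Construct $\mathcal L$ and evaluate $m^{-1/2}N$ at the vector of signs, to within $m^{-1/2}$.
\item Let $t_k(h)$ be the median of these values over the batches.
\item Let $\hat h$ be the least $h\in\mathcal H$ with $t_0(h)\ge\alpha$, or the largest if there is none. Return
\[
\hat S_j=\{k:t_0(\hat h)-t_k(\hat h)>\alpha\kappa^2/8\}.
\]
\end{enumerate}
\end{algo}

\section{Theoretical results}\label{sec:theory}

Throughout, $d\ge16$, $s\ge1$ and $0<\delta<1$. Constants such as $C_s$ depend only on their subscripts. Running times count arithmetic operations and elementary function evaluations on real numbers, and evaluations of the basis functions.

\begin{theorem}\label{thm:main}
Suppose that $\eta\le\kappa^4/(10^8L)$ and
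\begin{equation}\label{eq:n}
n\ \ge\ \frac{L^2}{\kappa^8}\,(2r)^{C_s(\log\log d)^s}\,\log\frac{d(1+\log B)}{\delta}.
\end{equation}
With probability at least $1-\delta$, Algorithm~\ref{alg:main} returns $\hat S_j=S_j$ for every node $j$ that satisfies Conditions~\ref{c1}--\ref{c3}. Its running time is at most
\[
2^{Cs}\{ndr\log(2+B+\Psi_{\max})\}^{C},
\]
where $C$ is an absolute constant and $\Psi_{\max}$ is the largest norm of the matrices \eqref{eq:design}.
\end{theorem}

The guarantee at node $j$ uses no assumption about the other nodes. For example, consider the additive model
\begin{equation}\label{eq:additive}
x_j=\sum_{k\in S_j}f_{jk}(x_k)+\epsilon_j,
\end{equation}
with each $f_{jk}$ in the span of $r$ known functions and $\epsilon_j$ centered, Gaussian and independent of $x_{-j}$. Multiply these functions by $y$, and include $y^2$ in $\psi_{jj}$. Then Conditions~\ref{c1} and \ref{c2} hold with $\eta=0$, $L=2$ and $B$ sufficiently large, whatever the joint distribution of the features.

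Theorem~\ref{thm:main} rests on the following deterministic result, which assumes nothing about the matrices.

\begin{theorem}\label{thm:list}
For $K\ge2$ there is a number $Q=Q(K,d,r)\le(2r)^{C_K(\log\log d)^{K-1}}$ with the following property. Given any $m\times r$ matrices $\Psi_1,\dots,\Psi_d$, Algorithm~\ref{alg:list} returns a list $\mathcal L$ of at most $2^{K+1}(Kd)^3\le e^Q/12$ matrices, each satisfying $0\preceq\Delta\preceq I$ and $\tr\Delta\le Q$. For every $u=\sum_{i=1}^K\Psi_{k_i}\beta_i$ and every $\xi\in\R^m$,
\begin{equation}\label{eq:list}
(u^T\xi)^2\le2^{K+1}\Big(\|u\|^2+\sum_{i=1}^K\|\beta_i\|^2\Big)\max_{\Delta\in\mathcal L}\xi^T\Delta\xi .
\end{equation}
The running time is at most $2^{CK}\{mdrQ\log(2+\max_k\|\Psi_k\|)\}^C$, with $C$ absolute.
\end{theorem}

The term $\sum_i\|\beta_i\|^2$ can be made negligible by rescaling the matrices. This costs a logarithmic factor in time and leaves $Q$ unchanged.

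We next verify the conditions for two classes of densities of the form
\begin{equation}\label{eq:pairwise}
p(x)\propto\exp\Big\{\sum_jV_j(x_j)+\sum_{(j,k)\in E}V_{jk}(x_j,x_k)\Big\},
\end{equation}
where $E$ has degree at most $s$ and $S_j$ is the neighborhood of $j$ in $E$. In the first class, edge strength is the only condition that remains.

\begin{corollary}\label{cor:lc}
Let \eqref{eq:pairwise} be log-concave, with potentials that are polynomials of degree at most $q$. Let $B$ bound the norms of the coefficient vectors at the nodes and all $\sigma_j^{\pm1}$. Then Condition~\ref{c2} holds with $L$ depending only on $s$ and $q$. Under Condition~\ref{c3}, Algorithm~\ref{alg:main} recovers $E$ with probability at least $1-\delta$ from
\[
\kappa^{-8}\exp\{C_{s,q}(\log\log d)^s\}\log\{d(1+\log B)/\delta\}
\]
observations.
\end{corollary}

The second class is infinite-dimensional.

\begin{corollary}\label{cor:an}
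Suppose that each potential in \eqref{eq:pairwise}, regarded as a function of two variables, extends analytically to $\{|\operatorname{Im}y|,|\operatorname{Im}z|\le1\}$, and is bounded there by $A(1+|y|+|z|)^q$, where $A\ge3$. Suppose also that $\pr(|x_j|>t)\le2e^{-t}$ for $t>0$, that $1/A\le\sigma_j\le1$, and that Conditions~\ref{c2} and \ref{c3} hold, for all $j$. With piecewise polynomial bases, Algorithm~\ref{alg:main} recovers $E$ with probability at least $1-\delta$ from
\[
L^2\kappa^{-8}\{2\log(AL/\kappa)\}^{C_{s,q}(\log\log d)^s}\log(d/\delta)
\]
observations.
\end{corollary}

For fixed $L$, $\kappa$ and $\delta$, and potentials of size $A=d^{O(1)}$, this is $\exp\{O(\log\log d)^{s+1}\}$.

\section{Extension to directed graphs and higher-order interactions}\label{sec:ext}

When a causal ordering is known, we may apply Theorem~\ref{thm:main} to $x_j$ and its predecessors, with the remaining matrices set to zero. This recovers the parents of $x_j$, in particular under the structural equations \eqref{eq:additive}.

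Interactions among at most $t$ variables are handled in the same way. We form one matrix \eqref{eq:design} for each set of at most $t-1$ other variables, and take $K=2^s$. To withhold $x_k$, we set to zero every matrix whose set contains $k$. The proof of Theorem~\ref{thm:main} is unchanged, with $Q=Q(2^s,d^{t-1},r)$. The exponent of $d$ in the running time is then $O(t)$, and is again free of $s$.

\section{Discussion}\label{sec:disc}

For bounded-degree pairwise models with a regular score, irrepresentability, eigenvalue bounds and weak interactions can all be dispensed with, without resorting to exhaustive search.

The result falls short of the best conceivable one in three respects. First, the sample size is quasi-polylogarithmic in $d$, and we do not know whether $O(\log d)$ is attainable in the same time. Second, its dependence on $r$ suits analytic potentials, but does not give minimax rates under finite smoothness. Third, the constants grow very quickly with $s$. The theorem establishes what is possible in polynomial time; we do not propose the algorithm in this form for data analysis, and we report no experiments.

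\appendix
\section{Appendix: Technical proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

We use Theorem~\ref{thm:list}, proved below, and the following result of Hsu, Kakade \& Zhang (2012). If $\E\exp(z^T\xi)\le\exp(\|z\|^2/2)$ for all $z$, and $\Delta\succeq0$, then
\begin{equation}\label{eq:hkz}
\pr\{\xi^T\Delta\xi>\tr\Delta+2(t\tr\Delta^2)^{1/2}+2t\|\Delta\|\}\le e^{-t}\qquad(t>0).
\end{equation}

\emph{Step 1: the seminorm on sparse combinations.} Let $u=\sum_{i\le K}\Psi_{k_i}\beta_i$ with $\sum_i\|\beta_i\|^2\le1$. If $\|u\|\ge1$, then \eqref{eq:list} gives $u^T\xi\le\|u\|\|\xi\|_*$. Hence $\|u\|^2\le\|u\|(\|u-\xi\|+\|\xi\|_*)$ for all $\xi$, and $N(u)=\|u\|$. In every case, therefore,
\begin{equation}\label{eq:Nu}
N(u)\ge\|u\|-1 .
\end{equation}

\emph{Step 2: population quantities.} Fix a node $j$ satisfying the conditions, and a step $h$ with $a=h/\sigma_j\le8\alpha<1$. Put $\gamma=hg_j(x)/2$, so that $\|\gamma\|_{L_2}=a/2$ and $\|\gamma^2\|_{L_2}\le La^2/4$. The variable $v$ in \eqref{eq:bayes} satisfies
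\[
v=-\zeta\{\log p_j(x_j-\zeta h\mid x_{-j})-\log p_j(x_j\mid x_{-j})\},
\]
so Condition~\ref{c2} gives $\|v/2-\gamma\|_{L_2}\le La^2/2$. Let $f=\tanh(v/2)$. Since $\tanh$ is $1$-Lipschitz and $|\tanh t-t|\le t^2$,
\begin{equation}\label{eq:fg}
\|f-\gamma\|_{L_2}\le La^2 .
\end{equation}
Let $u$ be the random variable obtained by multiplying the row \eqref{eq:design} by $\beta_{jk}/B$ and summing over $k\in S_j\cup\{j\}$. By Condition~\ref{c1}, $\|u-v/2\|_{L_2}\le\eta/2$. Hence
\begin{equation}\label{eq:uf}
\|u-f\|_{L_2}\le2La^2+\eta .
\end{equation}

Let $f_0=f$, and for $k\ne0,j$ let $f_k$ be the conditional mean of $\zeta$ given $w$ and $\{x_l:l\ne j,k\}$. If $k\notin S_j$ then $f_k=f$. If $k\in S_j$, the conditioning variables are functions of $(\zeta,x_{-k})$, and $\zeta$ is independent of $x$. So \eqref{eq:fg} and Condition~\ref{c3} give
\begin{equation}\label{eq:fk}
\|f_k\|_{L_2}\le\|\E(\gamma\mid x_{-k})\|_{L_2}+La^2\le\frac a2\Big(1-\frac{\kappa^2}2\Big)+La^2 .
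\end{equation}

\emph{Step 3: one batch.} Fix $k$, and use bold letters for vectors of values in the batch. Condition on the values of $w$ and $\{x_l:l\ne j,k\}$. This fixes $\mathcal L$. The entries of $\xi=\boldsymbol\zeta-\boldsymbol f_k$ are then independent and centered, and lie in intervals of length two. By Hoeffding's lemma, \eqref{eq:hkz} with $t=Q$, and a union bound,
\[
\|\xi\|_*\le2^{K/2+1}(5Q)^{1/2}
\]
with probability at least $11/12$. Since $|f_k|\le1$, the mean square of $m^{-1/2}\|\boldsymbol f_k\|-\|f_k\|_{L_2}$ is at most $\E f_k^4/(m\E f_k^2)\le1/m$, and it is zero if $f_k=0$. By Markov's inequality, each of the events
\[
\big|m^{-1/2}\|\boldsymbol f_k\|-\|f_k\|_{L_2}\big|\le4m^{-1/2},\qquad m^{-1/2}\|\boldsymbol u-\boldsymbol f\|\le4\|u-f\|_{L_2}
\]
has probability at least $15/16$. All three events hold with probability at least $3/4$.

For every $k$ we have $N(\boldsymbol\zeta)\le\|\boldsymbol f_k\|+\|\xi\|_*$. For $k\notin S_j$, including $k=0$, the vector $\boldsymbol u$ is a combination of the retained matrices. Then \eqref{eq:Nu} gives
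\[
N(\boldsymbol\zeta)\ge N(\boldsymbol u)-\|\boldsymbol u-\boldsymbol f\|-\|\xi\|_*\ge\|\boldsymbol f\|-2\|\boldsymbol u-\boldsymbol f\|-1-\|\xi\|_* .
\]
Put
\[
\tau=17La^2+8\eta+\{2^{K/2+1}(5Q)^{1/2}+6\}m^{-1/2}.
\]
Combining these bounds with \eqref{eq:fg}--\eqref{eq:fk}, and allowing for the numerical error, the value $t$ computed from the batch satisfies
\begin{equation}\label{eq:t}
|t-a/2|\le\tau\quad(k\notin S_j),\qquad t\le a/2-a\kappa^2/4+\tau\quad(k\in S_j),
\end{equation}
with probability at least $3/4$. The first two terms of $\tau$ are at most $0.011\alpha\kappa^2$ and $0.008\alpha\kappa^2$. The last is at most $0.03\alpha\kappa^2$ if $C_s$ in \eqref{eq:n} is large enough. Thus $\tau\le\alpha\kappa^2/20$.

\emph{Step 4: selection.} By Hoeffding's inequality, the median $t_k(h)$ violates \eqref{eq:t} with probability at most $e^{-b/8}$. So, with probability at least $1-\delta$, it satisfies \eqref{eq:t} for all relevant $j$, all $k$ and all $h\le8\alpha\sigma_j$ in $\mathcal H$.

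On this event, $t_0(h)<\alpha$ when $a\le\alpha$, and $t_0(h)\ge\alpha$ when $4\alpha\le a<8\alpha$. The grid contains a step of the latter kind, so $\alpha<\hat h/\sigma_j<8\alpha$. Therefore $t_0(\hat h)-t_k(\hat h)$ is at most $\alpha\kappa^2/10$ for $k\notin S_j$, and at least $3\alpha\kappa^2/20$ for $k\in S_j$. Hence $\hat S_j=S_j$. The running time follows from Theorem~\ref{thm:list}, because $Q\le m$. \qed

\subsection{Proof of Theorem~\ref{thm:list}}

We think of a $K$-tuple of variables as filling $K$ positions. Directions shared by a set $T$ of positions are absorbed into a matrix of low effective rank attached to $T$. If what remains at the different sets is nearly orthogonal, then \eqref{eq:list} follows. Otherwise two remainders are correlated, and we place them in a small common cluster. A variable may have to be copied into several clusters, but copying will cost much less than clustering gains.

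\paragraph{Constants.} Set
\[
\varepsilon=2^{-K},\quad \lambda=4^{-K-1},\quad \ell=4^K+\log(2K^2d^2),\quad \rho_0=(192\ell)^{-2/\varepsilon},\quad t_*=\lceil8\varepsilon^{-1}\log(2\ell)\rceil,
\]
and $\theta(D)=\rho_0^3(\lambda/D)^{2t_*}/12$. Let $D_1=r$ and $\omega_1=1$, and for $2\le i\le K$ let
\[
D_i=2^{K+2}D_{i-1}/\theta(D_{i-1}),\qquad \omega_i=\theta(D_{i-1})\,\omega_{i-1}.
\]
Then $D_i$ increases, $\omega_i$ decreases, and $\omega_iD_i=2^{(K+2)(i-1)}r$. Put $Q=D_K$. Since $\log(2D_i)\le C_K(\log\log d)\log(2D_{i-1})$, this obeys the stated bound. Also $Q\ge2\ell\ge\log\{12\cdot2^{K+1}(Kd)^3\}$.

\paragraph{Systems.} A \emph{type} is a nonempty subset of $\{1,\dots,K\}$. A \emph{system} is a finite set of \emph{leaves}. Each leaf $y$ has a position $i\le K$, a variable $k(y)\le d$, a mass $\mu(y)\ge(Kd)^{-2}$, and a \emph{tag} for every type $U\ni i$ with $|U|\ge2$. The total mass is at most one, so there are at most $(Kd)^2$ leaves.

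For a leaf $y$ in position $i$ and a type $T\ni i$, we define a \emph{node} $y^T$ of type $T$. If $T=\{i\}$, it is $y$ itself. Otherwise it consists of $T$ together with the tags of $y$ for all $U\supseteq T$, so that different leaves can give the same node. A node $v$ of type $T$ determines a node $v^U$ for each $U\supseteq T$. We write $v<c$ if $c=v^U$ for some $U\supsetneq T$.

The mass $\mu(c)$ of a node $c$ of type $U$ is the total mass of the leaves $y$ with position in $U$ and $y^U=c$. For each $T\subsetneq U$,
\begin{equation}\label{eq:mass}
\sum\{\mu(v):v<c,\ v\text{ of type }T\}\le\mu(c).
\end{equation}
A \emph{configuration} for $(k_1,\dots,k_K)$ consists of leaves $y_1,\dots,y_K$, with $y_i$ in position $i$ and $k(y_i)=k_i$, that agree on all the tags they have in common. It determines one node $c_T$ of each type $T$, and $c_T^U=c_U$ whenever $T\subseteq U$.

We attach an $m\times m$ matrix $\Lambda_c\succeq0$ to every node, with $\Lambda_y=\Psi_{k(y)}\Psi_{k(y)}^T$ for leaves. Define
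\[
M_c^+=I+\sum_{c'>c}\Lambda_{c'},\qquad M_c=M_c^++\Lambda_c,\qquad \Delta_c=(M_c^+)^{-1}-M_c^{-1},
\]
and the degrees of freedom $\df(c)=\tr(\Lambda_cM_c^{-1})=\tr(M_c^+\Delta_c)$. Then $0\preceq\Delta_c\preceq I$ and $\tr\Delta_c\le\df(c)$. If $v<c$, then $M_v^+\succeq M_c$. Finally, put $\omega(c)=\omega_{|T|}\mu(c)$ for $c$ of type $T$.

\begin{lemma}\label{lem:fit}
For any system, we can choose the matrices $\Lambda_c$ of the non-leaf nodes so that every node $c$, of type $T$ say, satisfies
\[
\sum_{v<c}\omega(v)\Delta_v\preceq2\omega(c)M_c^{-1},\qquad \df(c)\le D_{|T|}.
\]
This can be done within the time bound of Theorem~\ref{thm:list}.
\end{lemma}

\begin{proof}
Start with $\Lambda_c=0$ at the non-leaf nodes, and consider
\[
F=\sum_c\omega(c)(\log\det M_c-\log\det M_c^+)\ge0 .
\]
Initially $F\le r\log(1+\max_k\|\Psi_k\|^2)$. A change in $\Lambda_c$ affects only the terms of $c$ and of the nodes $v<c$. We apply the following two moves at non-leaf nodes for as long as possible.

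\emph{Move 1.} Suppose that the first inequality fails at $c$. Gaussian elimination finds $z$ with $z^TM_c^{-1}z=1$ and $\sum_{v<c}\omega(v)z^T\Delta_vz>2\omega(c)$. Add $zz^T$ to $\Lambda_c$. The term of $c$ increases by $\omega(c)\log2$. For $v<c$, let $a=z^T(M_v^+)^{-1}z\le1$ and $a'=z^TM_v^{-1}z\le a$. The term of $v$ changes by
\[
\omega(v)\log\frac{1+a'}{1+a}\le-\omega(v)\frac{a-a'}2=-\frac{\omega(v)}2z^T\Delta_vz .
\]
So $F$ decreases by at least $(1-\log2)\omega(c)$.

\emph{Move 2.} Suppose that $\omega(c)\df(c)>\omega(c)+2\sum_{v<c}\omega(v)\df(v)$. Halve $\Lambda_c$. The term of $c$ changes by
\[
\omega(c)\log\det(I-\Lambda_cM_c^{-1}/2)\le-\omega(c)\df(c)/2 .
\]
For $v<c$, let $a_1,\dots,a_m$ be the eigenvalues of $\Lambda_v^{1/2}(M_v^+)^{-1}\Lambda_v^{1/2}$. The term of $v$ is $\omega(v)\sum_i\log(1+a_i)$, and $\df(v)=\sum_ia_i/(1+a_i)$. The new $M_v^+$ dominates half of the old one, so this term increases by at most
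\[
\omega(v)\sum_i\log\frac{1+2a_i}{1+a_i}\le\omega(v)\df(v).
\]
So $F$ decreases by at least $\omega(c)/2$.

Since $\omega(c)\ge Q^{-1}(Kd)^{-2}$, the process stops after polynomially many moves. The first inequality then holds. For the second, leaves have $\df\le r=D_1$. If $c$ has a type of size $i\ge2$, then Move 2 does not apply, and \eqref{eq:mass} and induction give
\[
\omega_i\df(c)\le\omega_i+2^{K+1}\omega_{i-1}D_{i-1}\le2^{K+2}\omega_{i-1}D_{i-1}=\omega_iD_i.\qedhere
\]
\end{proof}

Call two types \emph{incomparable} if neither contains the other. Let $v$ and $v'$ have incomparable types $T$ and $T'$, and lie below the same node $c$ of type $T\cup T'$. We say that they are \emph{linked} if
\[
\tr(\Delta_vM_c\Delta_{v'}M_c)>\lambda .
\]

\begin{lemma}\label{lem:orth}
Suppose that no two nodes of a configuration for $(k_1,\dots,k_K)$ are linked. Then, for $u=\sum_i\Psi_{k_i}\beta_i$ and all $\xi$,
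\[
(u^T\xi)^2\le2\Big(\|u\|^2+\sum_i\|\beta_i\|^2\Big)\sum_U\xi^T\Delta_{c_U}\xi .
\]
\end{lemma}

\begin{proof}
Write $\Lambda_U$, $M_U$, $M_U^+$ and $\Delta_U$ for the matrices of $c_U$. We work in a direct sum of copies of $\R^m$, with a block $0$ and one block for each type. Let $\mathcal V_T$ be the subspace of vectors with arbitrary entries $z_U$ in the blocks $U\supseteq T$, with $\sum_{U\supseteq T}\Lambda_U^{1/2}z_U$ in block $0$, and with zeros elsewhere.

Let $E_T$ be the coordinate projection onto block $0$ and the blocks $U\supseteq T$. Let $J_T$ map $a\in\R^m$ to the vector with $a$ in block $0$, with $-\Lambda_U^{1/2}a$ in the blocks $U\supseteq T$, and with zeros elsewhere. Writing $*$ for the adjoint, $J_T^*J_T=M_T$. The range of $J_T$ is the orthogonal complement of $\mathcal V_T$ in the range of $E_T$. Hence the projection onto $\mathcal V_T$ is
\begin{equation}\label{eq:proj}
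E_T-J_TM_T^{-1}J_T^* .
\end{equation}
The same formula, with $U\supsetneq T$ in the definitions and with $M_T^+$, gives the projection onto $\mathcal V_T^+=\sum_{U\supsetneq T}\mathcal V_U$.

Let $\Pi_T$ be the difference of these two projections. It projects onto $\mathcal V_T\ominus\mathcal V_T^+$. By \eqref{eq:proj}, its $(0,0)$ block is $\Delta_T$, and
\[
E_U\Pi_TE_U=J_U\Delta_TJ_U^*\qquad(U\supsetneq T).
\]

If $T\subsetneq T'$, then $\mathcal V_{T'}\subseteq\mathcal V_T^+$, so $\Pi_T\Pi_{T'}=0$. If $T$ and $T'$ are incomparable and $U=T\cup T'$, then $E_TE_{T'}=E_U$, so
\[
\|\Pi_T\Pi_{T'}\|^2\le\tr(\Pi_T\Pi_{T'})=\tr(E_U\Pi_TE_U\Pi_{T'})=\tr(\Delta_TM_U\Delta_{T'}M_U)\le4^{-K-1}.
\]
There are fewer than $2^K$ types. It follows that any vectors $\phi_T$ in the ranges of the $\Pi_T$ satisfy
\begin{equation}\label{eq:riesz}
\Big\|\sum_T\phi_T\Big\|^2\ge\frac12\sum_T\|\phi_T\|^2 .
\end{equation}

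By polar decomposition, $\Psi_{k_i}\beta_i=\Lambda_{\{i\}}^{1/2}z_i$ with $\|z_i\|\le\|\beta_i\|$. Let $\tilde u$ have $u$ in block $0$, $z_i$ in block $\{i\}$, and zeros elsewhere. Then $\tilde u\in\sum_i\mathcal V_{\{i\}}$. By downward induction on the size of the type, this space is the sum of the ranges of the $\Pi_T$. So $\tilde u=\sum_T\phi_T$ with $\phi_T$ as above. Let $\tilde\xi$ have $\xi$ in block $0$ and zeros elsewhere. Then
\[
(u^T\xi)^2=\Big(\sum_U\langle\phi_U,\Pi_U\tilde\xi\rangle\Big)^2\le\sum_U\|\phi_U\|^2\sum_U\xi^T\Delta_U\xi,
\]
and \eqref{eq:riesz} completes the proof.
\end{proof}

\begin{lemma}\label{lem:cover}
Consider a bipartite graph on at most $2K^2d^2$ vertices, with positive weights $\pi(v)$ of total at most one. Let $D\ge1$. Suppose that there are matrices $0\preceq P_v\preceq I$ with $\tr P_v\le D$, such that $\sum_v\pi(v)P_v\preceq\theta(D)I$, and $\tr(P_vP_{v'})\ge\lambda$ on every edge. In polynomial time we can find vertex sets $A_a$ and numbers $0<\rho_a\le\rho_0$ such that
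\begin{enumerate}
\item[(i)] every edge has both ends in some $A_a$;
\item[(ii)] $\pi(A_a)\le\rho_a/2$ for every $a$;
\item[(iii)] $\sum_{a:v\in A_a}\rho_a^\varepsilon\le1$ for every $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be any nonempty subset of the edges. Write $\deg$ for degrees in $G$, $e(A)$ for the number of edges of $G$ inside $A$, and $\operatorname{vol}(A)=\sum_{v\in A}\deg(v)$. We claim that we can find a nonempty set $A$ of vertices of positive degree, and $0<\rho\le\rho_0$, with
\begin{equation}\label{eq:dense}
\pi(A)\le\rho/2,\qquad e(A)\ge\ell\rho^\varepsilon\operatorname{vol}(A).
\end{equation}

\emph{The claim implies the lemma.} Start with all edges in $G$. Given $A$, repeatedly remove from it any vertex $v$ that has fewer than $\ell\rho^\varepsilon\deg(v)$ neighbors in what remains of $A$. Fewer than $e(A)$ edges are lost, so some remain. Output the remaining set with $\rho$, delete its internal edges from $G$, and repeat until $G$ is empty. This gives (i) and (ii). Whenever $v$ belongs to an output set, its degree falls by a fraction of at least $\ell\rho_a^\varepsilon$. These fractions sum to at most the harmonic number of its initial degree, which is at most $\ell$. This gives (iii).

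\emph{Step 1: regularization.} Put $\nu_0(v)=\deg(v)/(2|G|)$ and $H=\{v:\nu_0(v)>2\pi(v)/\rho_0\}$, so that $\pi(H)\le\rho_0/2$. If $e(H)\ge|G|/3$, then $e(H)\ge\operatorname{vol}(H)/6$, and \eqref{eq:dense} holds with $A=H$ and $\rho=\rho_0$.

Otherwise, on one side of the graph, which we call the left, more than $|G|/3$ edges have their endpoint outside $H$. Keep only these edges. Repeatedly delete any vertex whose current degree is below $|G|\{\nu_0(v)+\pi(v)\}/12$. At most $|G|/6$ edges are lost, leaving a graph $G'$ with $|G|/6<|G'|\le|G|$. Let $\deg'$ denote its degrees, and put $\nu(v)=\deg'(v)/(2|G'|)$. Its vertices satisfy
\begin{equation}\label{eq:reg}
\pi(v)\le24\nu(v),\qquad \deg(v)\le24\deg'(v),\qquad \nu(v)\le12\pi(v)/\rho_0\ \text{ for $v$ on the left}.
\end{equation}

\emph{Step 2: the walk on $G'$ mixes slowly.} Let $W$ be the transition operator of the simple random walk on $G'$. It is a self-adjoint contraction of $L_2(\nu)$. For a left vertex $x$, let $f_t^x(v)=W^t(x,v)/\nu(v)$. Let $Z_t$ be the maximum of $\|f_t^x\|_\nu^2$ over left vertices. Then $Z_t$ is nonincreasing, $Z_t\ge1$ and $\log Z_0\le2\ell$.

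Let $\Phi(v)$ equal $P_v$ on the left and zero on the right, and define $\Phi'$ with the sides exchanged. Use the trace inner product for matrices. Each side has $\nu$-measure $1/2$, so $\|\Phi\|_\nu^2\le D/2$, $\|\Phi'\|_\nu^2\le D/2$ and $\langle W\Phi,\Phi'\rangle_\nu\ge\lambda/2$. Hence $\|W\Phi\|_\nu^2\ge\lambda^2/(2D)$. By the spectral theorem and Jensen's inequality, for $t\ge1$,
\[
\|W^t\Phi\|_\nu^2\ge\frac{\|W\Phi\|_\nu^{2t}}{\|\Phi\|_\nu^{2t-2}}\ge\frac D2\Big(\frac\lambda D\Big)^{2t}.
\]
For an upper bound, let $\bar P=\sum_x\nu(x)P_x$, with sums over $x$ running over the left side. Then $\tr\bar P\le D/2$, and $\bar P\preceq12\theta(D)\rho_0^{-1}I$ by \eqref{eq:reg}. Since $W^t\Phi=\sum_x\nu(x)f_t^xP_x$ and $\tr(P_xP_{x'})\ge0$,
\[
\|W^t\Phi\|_\nu^2=\sum_{x,x'}\nu(x)\nu(x')\langle f_t^x,f_t^{x'}\rangle_\nu\tr(P_xP_{x'})\le Z_t\tr\bar P^2\le6Z_tD\theta(D)/\rho_0 .
\]
At $t=t_*$, the two bounds and the definition of $\theta$ give $Z_{t_*}\ge\rho_0^{-2}$.

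If $Z_{t+1}<Z_t^{1-\varepsilon/8}$ held for all $t<t_*$, we would have $\log Z_{t_*}\le2\ell\exp(-\varepsilon t_*/8)\le1$, a contradiction. So for some $t<t_*$, writing $Z=Z_t$,
\[
Z\ge\rho_0^{-2},\qquad Z_{t+1}\ge Z^{1-\varepsilon/8}.
\]

\emph{Step 3: a level set.} Let $x$ attain $Z_{t+1}$, and put $f=f_t^x+f_{t+1}^x$. The two summands are supported on opposite sides. Let $(X,X')$ be one step of the stationary walk. Since $Wf_t^x=f_{t+1}^x$,
\[
\E f(X)=2,\qquad \E f(X)^2\le2Z,\qquad \E f(X)f(X')\ge2Z^{1-\varepsilon/8}.
\]
The product of two numbers is their minimum times their maximum, and $\E\max\{f(X),f(X')\}^2\le4Z$. So the Cauchy--Schwarz inequality gives
\[
\int_0^\infty2z\pr\{f(X)>z,\ f(X')>z\}\,dz=\E\min\{f(X),f(X')\}^2\ge Z^{1-\varepsilon/4}.
\]
Let $z_0=Z^{1-\varepsilon/4}/8$. Since $\pr\{f(X)>z\}\le2/z$, the range $z\le z_0$ contributes at most $Z^{1-\varepsilon/4}/2$ to the integral. Also $\int_0^\infty2z\pr\{f(X)>z\}\,dz\le2Z$. Hence, for some $z>z_0$, the set $A=\{f>z\}$ is nonempty and
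\[
\pr(X\in A,\ X'\in A)\ge\tfrac14Z^{-\varepsilon/4}\nu(A),\qquad \nu(A)\le16Z^{\varepsilon/4-1}.
\]
The probability on the left is the fraction of the edges of $G'$ that lie inside $A$. So \eqref{eq:reg} gives
\[
e(A)\ge Z^{-\varepsilon/4}\operatorname{vol}(A)/192,\qquad \pi(A)\le384Z^{\varepsilon/4-1}.
\]
Take $\rho=Z^{-1/2}\le\rho_0$. Since $Z^{\varepsilon/4}\ge192\ell$ and $Z^{1/2-\varepsilon/4}\ge768$, this proves \eqref{eq:dense}. The construction examines only polynomially many times, vertices and level sets.
\end{proof}

\paragraph{Refinement.} Take a system with matrices from Lemma~\ref{lem:fit}, and incomparable types $T$ and $T'$. Let $U=T\cup T'$ and $i=|U|$. For each node $c$ of type $U$, form the bipartite graph of linked pairs among the nodes $v<c$ of types $T$ and $T'$. Put
\[
\pi(v)=\frac{\mu(v)}{2\mu(c)},\qquad P_v=M_c^{1/2}\Delta_vM_c^{1/2}.
\]
The weights sum to at most one by \eqref{eq:mass}. Since $M_c\preceq M_v^+$, we have $P_v\preceq I$ and $\tr P_v\le\df(v)\le D_{i-1}$. Since $\omega(v)\ge\omega_{i-1}\mu(v)$, Lemma~\ref{lem:fit} gives
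\[
\sum_v\pi(v)P_v\preceq(\omega_i/\omega_{i-1})I=\theta(D_{i-1})I .
\]
Lemma~\ref{lem:cover} therefore yields sets $A_a$ and numbers $\rho_a$. We use different symbols $a$ for different nodes $c$.

The \emph{refinement along $(T,T')$} is the following system. Leaves with position outside $U$ are kept. For any other leaf $y$, let $v(y)=y^T$ if its position is in $T$, and let $v(y)=y^{T'}$ otherwise. Replace $y$ by one copy for each $a$ with $v(y)\in A_a$. This copy has $U$-tag $a$ and mass $\rho_a^\varepsilon\mu(y)$, and is otherwise unchanged. By (iii), the copies of $y$ have total mass at most $\mu(y)$. Finally, delete all leaves of mass below $(Kd)^{-2}$.

\begin{algo}[Construction of $\mathcal L$]\label{alg:list}\leavevmode
\begin{enumerate}
\item Start from the system with one leaf of mass $1/(Kd)$ for each position and each variable, and with all tags equal to $0$.
\item Grow a tree of systems to depth $R=\lfloor\log(Kd)/\log(192\ell)\rfloor$. Apply Lemma~\ref{lem:fit} to each system, and take as its children its refinements along all incomparable pairs.
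\item Return the matrices $\Delta_c$ of all nodes of all these systems.
\end{enumerate}
\end{algo}

\paragraph{Completion of the proof.} Each system has at most $4^K\le192\ell$ children. So the tree contains at most $2Kd$ systems, each with at most $2^K(Kd)^2$ nodes. This bounds $|\mathcal L|$. Lemmas~\ref{lem:fit} and \ref{lem:cover} give the running time and the bound $\tr\Delta_c\le D_K=Q$.

Fix $(k_1,\dots,k_K)$. We follow a path down the tree, maintaining a configuration for this tuple such that
\begin{equation}\label{eq:inv}
\mu(y_i)\ge\frac1{Kd}\prod_{V\ni i,\ |V|\ge2}\mu(c_V)^\varepsilon\qquad(i=1,\dots,K).
\end{equation}
This holds at the root. The product has fewer than $2^{K-1}=1/(2\varepsilon)$ factors, and $\mu(c_V)\ge\mu(y_i)$. So \eqref{eq:inv} implies $\mu(y_i)\ge(Kd)^{-1}\mu(y_i)^{1/2}$, that is,
\begin{equation}\label{eq:survive}
\mu(y_i)\ge(Kd)^{-2}.
\end{equation}

Suppose that two nodes $c_T$ and $c_{T'}$ of the configuration are linked. In the refinement along $(T,T')$, some set $A_a$ contains both. For each $i\in U=T\cup T'$, replace $y_i$ by its copy with tag $a$. The resulting leaves again agree on their common tags.

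Consider the masses before the final deletion. The symbol $a$ determines the old $U$-tag. Hence every leaf contributing to a new node $c_V$ comes from a leaf that contributed to the old one, and no $\mu(c_V)$ increases. By (ii), the new mass of $c_U$ is at most
\[
\sum_{v\in A_a}\mu(v)=2\mu(c_U)\pi(A_a)\le\rho_a\mu(c_U),
\]
where the masses displayed are the old ones. For $i\in U$, the left side of \eqref{eq:inv} is thus multiplied by $\rho_a^\varepsilon$, and the right side by at most $\rho_a^\varepsilon$. For $i\notin U$, the left side is unchanged and the right side does not increase. So \eqref{eq:inv} persists. By \eqref{eq:survive}, the leaves of the configuration survive the deletion, which can only lower the right side of \eqref{eq:inv}.

Each such step multiplies $\prod_{|V|\ge2}\mu(c_V)$ by at most $\rho_0=(192\ell)^{-2^{K+1}}$. This product starts at no more than one, and by \eqref{eq:survive} it never falls below $(Kd)^{-2^{K+1}}$. So at most $R$ steps are possible. Some system in the tree therefore contains a configuration for the tuple with no linked nodes, and Lemma~\ref{lem:orth} gives \eqref{eq:list}. \qed

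\subsection{Proof of Corollary~\ref{cor:lc}}

Monomial bases give Condition~\ref{c1} with $\eta=0$ and $r\le(q+1)^2$. The vector $z=(x_k:k\in S_j\cup\{j\})$ is log-concave, being a marginal of a log-concave vector. Write $z=\E z+\Sigma^{1/2}t$, where $\Sigma$ is its covariance matrix.

The vector $t$ is isotropic and log-concave, in dimension at most $s+1$. Its density is therefore bounded below on the ball of radius $1/9$ about the origin, and its moment of each order is bounded above, by constants depending only on $s$ and the order (Lov\'asz \& Vempala, 2007, \S5). Consequently, on polynomials in $t$ of degree at most $q$, the $L_2$ norm, the $L_4$ norm and the Euclidean norm of the coefficients agree up to factors depending only on $s$ and $q$. The score is such a polynomial, so $\|g_j^2\|_{L_2}\le C_{s,q}/\sigma_j^2$.

Differentiation in $x_j$ is differentiation in $t$ along a fixed vector $e$. Integration by parts gives $\E(g_jt)=-e$. Hence $\|e\|^2=-\E(g_j\,e^Tt)\le\|e\|/\sigma_j$, and $\|e\|\le1/\sigma_j$. The equivalence of norms now yields
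\[
\|\partial^ig_j/\partial x_j^i\|_{L_2}\le C_{s,q}\,\sigma_j^{-i-1}\qquad(1\le i\le q).
\]
The Taylor expansion of $\log p_j(x_j+h\mid x_{-j})$ in $h$ is finite, so Condition~\ref{c2} follows. Now apply Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollary~\ref{cor:an}}

For a positive integer $R$, divide $[-R-1,R+1]^2$ into squares of side $1/2$. On each square, approximate a potential by its Taylor polynomial about the center, of degree $R$ in each variable. Use zero outside the squares. This requires $r=O(R^4)$ basis functions.

By Cauchy's estimates on the unit polydisc, the Taylor coefficients are at most $A(2R+5)^q$ in absolute value. The error on the squares is thus at most $A(2R+5)^q4^{-R}$. For $|h|\le\sigma_j\le1$, the point $(x_j+h,x_k)$ lies outside the squares with probability at most $4e^{-R}$. By the Cauchy--Schwarz inequality and the tail bound, this event contributes at most $C_qAe^{-R/4}$ to the $L_2$ error.

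At most $s+1$ potentials involve $x_j$. So Condition~\ref{c1} holds with $\eta=\kappa^4/(10^8L)$ for $R=\lceil C_{s,q}\log(AL/\kappa)\rceil$, and with $\log B\le C_{s,q}R$. Now apply Theorem~\ref{thm:main}. \qed

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Arora, S., Barak, B. \& Steurer, D. (2015). Subexponential algorithms for unique games and related problems. \emph{J. ACM} 62.

Ceylan, C. \& Gutmann, M. U. (2018). Conditional noise-contrastive estimation of unnormalised models. arXiv:1806.03664.

Chandrasekaran, G., Meka, R. \& Stavropoulos, K. (2025). Sparse linear regression is easy on random supports. arXiv:2511.06211.

Cohen, M. B. \& Peng, R. (2015). $\ell_p$ row sampling by Lewis weights. \emph{Proc. STOC}.

Diaconis, P. \& Saloff-Coste, L. (1996). Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6.

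Forster, J. (2002). A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. Syst. Sci.} 65.

Gutmann, M. \& Hirayama, J. (2011). Bregman divergence as general framework to estimate unnormalized statistical models. \emph{Proc. UAI}; arXiv:1202.3727.

Hsu, D., Kakade, S. M. \& Zhang, T. (2012). A tail inequality for quadratic forms of subgaussian random vectors. \emph{Electron. Commun. Probab.} 17.

Hyv\"arinen, A. (2005). Estimation of non-normalized statistical models by score matching. \emph{J. Mach. Learn. Res.} 6.

Kelner, J., Koehler, F., Meka, R. \& Moitra, A. (2020). Learning some popular Gaussian graphical models without condition number bounds. \emph{Proc. NeurIPS}.

Kelner, J., Koehler, F., Meka, R. \& Rohatgi, D. (2023). Feature adaptation for sparse linear regression. arXiv:2305.16892.

Lov\'asz, L. \& Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. \emph{Random Struct. Algor.} 30.

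Meinshausen, N. \& B\"uhlmann, P. (2006). High-dimensional graphs and variable selection with the lasso. \emph{Ann. Statist.} 34.

Misra, S., Vuffray, M. \& Lokhov, A. Y. (2020). Information theoretic optimal learning of Gaussian graphical models. \emph{Proc. COLT}.

Shah, A., Shah, D. \& Wornell, G. W. (2021). On learning continuous pairwise Markov random fields. \emph{Proc. AISTATS}; arXiv:2010.15031.

Smedira, D., Jayakumar, A., Misra, S., Vuffray, M. \& Lokhov, A. Y. (2026). Finite sample bounds for learning with score matching. arXiv:2605.14168.

Sun, S., Kolar, M. \& Xu, J. (2015). Learning structured densities via infinite dimensional exponential families. \emph{Proc. NeurIPS}.

Voorman, A., Shojaie, A. \& Witten, D. (2014). Graph estimation with joint additive models. \emph{Biometrika} 101; arXiv:1304.4654.

Yang, E., Ravikumar, P., Allen, G. I. \& Liu, Z. (2015). Graphical models via univariate exponential family distributions. \emph{J. Mach. Learn. Res.} 16.

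Yang, Z., Ning, Y. \& Liu, H. (2018). On semiparametric exponential family graphical models. \emph{J. Mach. Learn. Res.} 19.

\endgroup
\end{document}
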